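\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\M}{\mathbb{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\pfend}{\hfill$\Box$\medskip}

\title{Non-Orthogonal Finite Groups Acting Smoothly on Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\small
We show that for every $d\ge 14$ there is a finite group which acts smoothly and faithfully on the standard sphere $S^d$ and is not isomorphic to a subgroup of $\Or(d+1)$. This settles a problem left open by Zimmermann, who had found topological actions with this property. The group can be simple: Janko's sporadic group $J_1$, whose smallest faithful representation has dimension $56$, acts on $S^{30}$. The gap between the two dimensions can also exceed every polynomial bound.

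Our approach is to prescribe small representations of a few visible subgroups which agree on their intersections, and to count how the orbits of these subgroups fit together. All counts are done by hand.

A count of the same kind, based on triality, shows that the Monster can save at most $23$ dimensions in this way.
\end{abstract}

\section{Introduction}

In this paper, we will construct smooth actions of finite groups on spheres whose dimension is too small to admit any faithful linear action of the same group. We use only classical facts about the groups $J_1$ and $\SL_2(p)$, and elementary handle theory.

\smallskip
For a finite group $G$, let $\ell(G)$ be the smallest dimension of a faithful real representation. So $G$ acts faithfully and linearly on $S^d$ precisely if $\ell(G)\le d+1$. Many smooth actions on spheres are not conjugate to linear ones. The problem considered here concerns only the abstract group:
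\begin{quote}
\it If $G$ acts smoothly and faithfully on $S^d$, is $G$ isomorphic to a subgroup of $\Or(d+1)$?
\end{quote}
The answer is positive for $d\le 3$, see~\cite{DL}, and for orientation-preserving actions on $S^4$, see~\cite{CKS}. It is positive for $p$-groups by a theorem of Dotzel and Hamrick~\cite{DH}, and for various metacyclic and simple groups by~\cite{Zi08}. Zimmermann~\cite{Zi17} found counterexamples for \emph{topological} actions in every dimension $d>5$, and left the smooth case open. To our knowledge, no smooth counterexample has been given before.

\medskip
We obtain counterexamples for all $d\ge14$ (Theorem~\ref{thm:all}). The smallest of them and a simple one are
$$\begin{array}{lll}
G=\SL_2(11)\circ Q_8 & \hbox{acting on } S^{14}, & \hbox{with } \ell(G)\ge 20,\\[2pt]
G=J_1 & \hbox{acting on } S^{30}, & \hbox{with } \ell(G)=56,
\end{array}$$
where $\circ$ denotes the central product. For large $d$ we find perfect groups acting on $S^d$ with
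$$\ell(G)\ \ge\ d^{\,(1-o(1))\log_2 d}$$
(Theorem~\ref{thm:gap}). All these actions extend to the disc $D^{d+1}$. So they also give finite groups of diffeomorphisms of $\R^{d+1}$ which do not embed in $\Or(d+1)$.

\paragraph{A strategy for lowering the dimension.}
Our point of view resembles that of the computation of the order of the Monster by H\"ohn and Seysen~\cite{HS}. There the group is accessible only through two visible subgroups, given as in Conway's construction~\cite{Co} by matrices which agree on the intersection. The global result is then read off from tables recording how the orbits of the subgroups split and fuse.

We also start with representations of a few visible subgroups of $G$ which agree on their intersections. However, we choose them so small that they \emph{cannot} come from a representation of~$G$. They can still serve as the tangent representations of a manifold. We take a ball for each coset of a visible subgroup and join these balls according to a coset graph. Counting orbits shows that almost every solvable subgroup fixes a tree in this graph. This allows us to complete the manifold to a disc without raising its dimension. For $J_1$ this gives the result directly. For $\SL_2(p)$ we glue $2$-dimensional representations to a vector bundle over the disc, and we enlarge the gain by taking tensor products.

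\smallskip
The topological tools are not new. Contractible complexes without fixed points go back to Floyd and Richardson and were studied systematically by Oliver~\cite{Ol75}. Their thickening to discs is due to Edmonds and Lee~\cite{EL}. The closest earlier work is~\cite{Ol96}, where Oliver builds equivariant bundles from compatible representations of subgroups in order to prescribe fixed point sets. His construction stabilizes freely, whereas our problem is entirely about the dimension. Lemma~\ref{lem:free} and our graph for $\PSL_2(p)$ are adapted from Oliver and Segev~\cite{OS}. Representations were glued along their graphs, for a different purpose, in~\cite{PSC}. The class function used in Section~\ref{sec:bundle} is the Brauer lift of Green~\cite{Gr55}.

\paragraph{Outline.}
Section~\ref{sec:construction} reduces the construction of an action on a disc to a list of conditions on a graph and a character. In Section~\ref{sec:J1} we verify them for $J_1$. In Section~\ref{sec:PSL} we do the same for $\PSL_2(p)$ and construct the bundle. The results stated above are deduced in Section~\ref{sec:spheres}, which ends with a lower bound for the Monster.

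\section{Construction of the actions}\label{sec:construction}

We first define the data from which an action is built. The second subsection contains an algebraic lemma, and the third one the construction itself.

\subsection{Gluing data}

All groups denoted by $G$ are finite, and all actions on manifolds are smooth. A \emph{$G$-graph} is a finite $G$-CW complex of dimension at most~$1$. Trees are non-empty, and ``acyclic'' refers to integral homology. We write $X^L$ for the set of points of $X$ fixed by $L$.

\begin{Definition}\rm\label{def:datum}
A \emph{gluing datum} for $G$ consists of a $G$-graph $Y$ with solvable stabilizers and a difference $\chi$ of two characters of real representations of $G$, subject to the following conditions.
\begin{itemize}
\item[(G1)] Every solvable subgroup $L$ fixes a vertex. If $|L|>3$, then $Y^L$ is a tree. A subgroup $L$ of order $2$ or $3$ is called \emph{exceptional} if $Y^L$ is not a tree.
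\item[(G2)] The restriction of $\chi$ to each vertex stabilizer, and hence to each solvable subgroup $L$, is the character of a real representation $V_L$. We put $n(L)=\dim (V_L)^L$ and $n=\chi(1)$.
\item[(G3)] If $L$ is an edge stabilizer, then $n(L)\ge2$, and $n(L')<n(L)$ for all solvable $L'\supsetneq L$. Moreover, every absolutely irreducible real representation of $L$ occurs in $V_L$.
\item[(G4)] If $L$ is exceptional, then $n(L)\ge4$, and $n(L')\le n(L)-2$ for all solvable $L'\supsetneq L$.
\item[(G5)] We have $n\ge6$, and $n(L)\le n-4$ for all solvable $L\ne1$.
\end{itemize}
\end{Definition}

By (G4) and (G5), the conclusions of (G3) also hold when $L$ is exceptional or trivial. An \emph{orbit of handles of index $k$ and type $L$} is a manifold $G\times_L(D^k\times D(W))$. Here $L$ is solvable, $\R^k\oplus W\cong V_L$ with $L$ acting trivially on $\R^k$, and $D(W)$ is the unit ball of $W$. We will show:

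\begin{Theorem}\label{thm:disc}
If $G$ has a gluing datum, then $G$ acts faithfully on the disc $D^n$. The disc is built from orbits of handles of index at most~$3$. Those of index $2$ have exceptional or trivial type, and those of index~$3$ have trivial type.
\end{Theorem}

\subsection{A stably free module}

We use two classical facts about a finitely generated $\Z K$-module for a finite group $K$. It is projective if its restrictions to the Sylow subgroups are projective~\cite{Ri}. If it is projective, it is stably free as soon as its restrictions to all hyperelementary subgroups are stably free \cite[\S9]{Sw}. Hyperelementary groups are solvable.

\begin{Lemma}\label{lem:free}
Let $X$ be a finite $K$-CW complex of dimension at most $k$, with $k\ge1$, whose reduced homology vanishes in degrees less than $k$. Assume that $X^R$ is acyclic for every solvable subgroup $R\neq1$ of $K$. Then $H_k(X)$ is a stably free $\Z K$-module.
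\end{Lemma}

\pf The group $H_k(X)$ is free abelian. Let $R\ne1$ be solvable, and let $X_s$ be the union of the subcomplexes $X^{R'}$ with $1\ne R'\le R$. These subcomplexes are acyclic and their family is closed under intersections. So $X_s$ is acyclic by the Mayer--Vietoris sequence. Hence
$$0\to H_k(X)\to C_k(X,X_s)\to\cdots\to C_0(X,X_s)\to0$$
is exact. The chain groups are free over $\Z R$, because $R$ permutes the cells outside $X_s$ freely. Thus $H_k(X)$ is stably free over $\Z R$, and the two facts above apply. \pfend

\subsection{Attaching handles}

Fix a gluing datum, and write $\chi$ as the difference of the characters of real representations $V_+$ and $V_-$ of $G$. A \emph{framing} of a $G$-manifold $M$ is an equivariant isomorphism
$$TM\oplus(M\times V_-)\ \cong\ M\times V_+ .$$
If $M$ is framed and $L$ is solvable, every component of $M^L$ has dimension $n(L)$. Corners are always rounded equivariantly.

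\begin{Lemma}\label{lem:handle}
Let $M$ be a compact framed $G$-manifold, and let $f:S^{k-1}\to\partial M$ be an embedding. Assume that all points of its image have stabilizer $L$, and that the image is disjoint from its translates by the elements of $G\setminus L$. Suppose that one of the following holds:
\begin{itemize}
\item[\rm(a)] $k=1$, and $L$ is solvable and satisfies the conclusions of {\rm(G3)};
\item[\rm(b)] $k=2$, and $L$ is exceptional or trivial;
\item[\rm(c)] $k=3$ and $L=1$.
\end{itemize}
Then an orbit of handles of index $k$ and type $L$ can be attached along $f$ such that the framing extends.
\end{Lemma}

\pf For a real representation $U$ of $L$, let $A(U)$ be its group of equivariant isometries. This is a product of orthogonal, unitary and symplectic groups, and the orthogonal factors belong to the absolutely irreducible constituents. Let $\R^k\oplus W\cong V_L$, so that $V_+\cong W\oplus\R^k\oplus V_-$ over $L$.

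The inclusion $A(W)\to A(V_+)$ is surjective on $\pi_{k-1}$ and, for $k\ge2$, injective on $\pi_{k-2}$. Indeed, in case~(a) every absolutely irreducible representation of $L$ occurs in $W$. In case~(b) the group $A(W)$ is $\Or(a)$, $\Or(a)\times \Or(b)$ or $\Or(a)\times \mathrm U(b/2)$ for $|L|=1$, $2$ or $3$, with $a\ge2$ and $b\ge4$. The group $A(V_+)$ has factors of the same kind. In case~(c) we have $A(W)=\Or(n-3)$ with $n-3\ge3$.

The normal bundle $\nu$ of $f$ in $\partial M$ is an $L$-vector bundle with fibre $W$, and the framing trivializes $\nu\oplus\R^k\oplus V_-$. By the injectivity, $\nu\cong S^{k-1}\times W$. Each such trivialization defines an attaching map. The obstruction to extending the framing $L$-equivariantly over one handle lies in $\pi_{k-1}(A(V_+))$. A change of the trivialization by an element of $\pi_{k-1}(A(W))$ changes the obstruction by the image of that element. So we can make it vanish. The other handles of the orbit and their framings are obtained by translation. \pfend

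\noindent{\bf Proof of Theorem~\ref{thm:disc}:}

\emph{Step 1: enlarging the graph.} Let $L$ run through representatives of the classes of exceptional subgroups, and put $K=N_G(L)/L$. We add orbits of edges with stabilizer $L$ until $Y^L$ is connected. This does not change the fixed set of a non-trivial subgroup which is not conjugate to~$L$. A non-trivial solvable subgroup of $K$ has a solvable preimage of order greater than $3$. So by (G1) and Lemma~\ref{lem:free}, the $\Z K$-module $H_1(Y^L)$ is stably free. Each further orbit of loops with stabilizer $L$ adds a summand $\Z K$. Thus we may assume that $H_1(Y^L)$ is free over $\Z K$. Finally, we add free orbits of edges until $Y$ is connected. Condition (G3) holds for all new edges.

\smallskip
\emph{Step 2: thickening the graph.} For each orbit $G/H$ of vertices we take the framed manifold $G\times_H D(V_H)$. Let $L\le H$ be the stabilizer of an edge at the vertex fixed by $H$. By (G3), infinitely many unit vectors of $V_H$ have stabilizer exactly $L$ in $H$. So we can assign to the ends of the edges of $Y$, equivariantly and injectively, boundary points of the corresponding balls. By Lemma~\ref{lem:handle}(a), we can attach a handle of index~$1$ for each edge. The result is a framed manifold $M$ with solvable stabilizers which is $G$-homotopy equivalent to $Y$.

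\smallskip
The remaining steps use the following general position argument. Let $L$ be exceptional or trivial, and let $\partial_LM$ be the set of boundary points with stabilizer exactly $L$. Suppose that $M^L$ is connected and has only handles of index at most $1$ if $L\ne1$, and at most $2$ if $L=1$. The dual handles then have index at least $3$, respectively $4$. The complement of $\partial_LM$ in $\partial M^L$ is a finite union of submanifolds of codimension at least $2$, respectively $4$, by (G4) and (G5). Hence every loop in $M^L$ is homotopic to a loop in $\partial_LM$, and for $L=1$ the same holds for $2$-spheres. The group $N_G(L)/L$ acts freely on $\partial_LM$, and the quotient has dimension at least $3$, respectively~$5$. So any finite number of such loops or spheres can be made disjointly embedded in the quotient. Then Lemma~\ref{lem:handle} applies to all of them.

\smallskip
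\emph{Step 3: the exceptional subgroups.} For each $L$ as in Step~1, we attach orbits of handles of index $2$ and type $L$ along a $\Z K$-basis of $H_1(M^L)$. This makes $M^L$ acyclic and does not affect the other non-trivial subgroups, apart from the conjugates of $L$. Now every non-trivial solvable subgroup has an acyclic fixed set.

\smallskip
\emph{Step 4: making $M$ contractible.} We attach free orbits of handles of index $2$ along generators of $\pi_1(M)$. Then $M$ is simply connected and $G$-homotopy equivalent to a finite $G$-CW complex of dimension at most $2$. By Lemma~\ref{lem:free}, $H_2(M)$ is stably free over $\Z G$. Each further free orbit, attached along a null-homotopic loop, adds a summand $\Z G$. So we may assume that $H_2(M)=\pi_2(M)$ is free. We attach free orbits of handles of index~$3$ along a basis. The resulting manifold is simply connected and acyclic.

Its dual handles have index at least $n-3\ge3$, so its boundary is simply connected. Since $n\ge6$, it is diffeomorphic to $D^n$ by the $h$-cobordism theorem \cite[\S9]{Mi}. The action is faithful by~(G5). \pfend

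\section{Counting the fixed points for $J_1$}\label{sec:J1}

In this section $G=J_1$. We will show:

\begin{Proposition}\label{prop:J1}
The group $J_1$ has a gluing datum with $n=31$.
\end{Proposition}

We use the following facts, see~\cite{Ja,Atlas}. The group has order $2^3\cdot3\cdot5\cdot7\cdot11\cdot19$, and its elements have orders $1$, $2$, $3$, $5$, $6$, $7$, $10$, $11$, $15$ and $19$. There is one class of subgroups of each prime order. The centralizer of an involution is $2\times A_5$. The Sylow normalizers are
$$H_2=2^3{:}7{:}3,\quad H_3=S_3\times D_{10},\quad H_7=7{:}6,\quad H_{11}=11{:}10,\quad H_{19}=19{:}6 .$$
Here $D_{m}$ is dihedral of order $m$, the last three groups are Frobenius groups, and $H_3$ is also the normalizer of a subgroup of order $5$. All irreducible representations are realizable over~$\R$, and the smallest non-trivial degree is $56$.

It follows that there is one class of subgroups of each of the types $2^2$, $6$, $10$ and $7{:}3$. Their normalizers are $2\times A_4\le H_2$, $2\times S_3$, $2\times D_{10}$ and $7{:}6$. A non-trivial solvable subgroup normalizes a non-trivial elementary abelian subgroup, and every solvable subgroup of $2\times A_5$ normalizes a subgroup of order $3$, $5$ or $8$. So every solvable subgroup lies in a conjugate of some $H_r$.

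\subsection{The graph}

The graph $Y$ has five orbits of vertices $G/H_r$ and six orbits of edges:
$$\begin{array}{c|cccccc}
\hbox{edge stabilizer} & 7{:}3 & 2^2 & 6 & 6 & 6 & 10\\ \hline
\hbox{ends} & H_7,\,H_2 & H_2,\,H_3 & H_3,\,H_2 & H_3,\,H_7 & H_3,\,H_{19} & H_3,\,H_{11}
\end{array}$$
In each case we choose conjugates of the two vertex groups which contain the edge group, and we attach the orbit of edges by the two projections of coset spaces.

\begin{Lemma}\label{lem:J1graph}
The graph $Y$ satisfies {\rm(G1)}.
\end{Lemma}

\pf Let $L$ be solvable of order greater than $3$, and put $N=N_G(L)$.

Assume first that $L$ fixes an edge, so that $L$ appears in Table~\ref{tab:J1}. In any vertex or edge group $H\ge L$, the $G$-conjugates of $L$ form a single class. Hence $N$ is transitive on $(G/H)^L$, and this set has $|N:N\cap H|$ elements. In each case there is one orbit of vertices with exactly one fixed point, which we call the centre. Every other orbit with fixed vertices, called a leaf orbit, is joined to the orbit of the centre by exactly one orbit containing fixed edges, and there are no further fixed edges. The group $N\cap H$ has the same order for the leaf group and for the corresponding edge group. So the map from these fixed edges to their leaves is an $N$-map between transitive sets of equal size, and hence bijective. Thus $Y^L$ is a star.

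\begin{table}[ht]
\centering\small
\begin{tabular}{|c|r|c|c|r|l|}
\hline
$L$ & $|N|$ & centre & leaf orbits & $|N\cap H|$ & No.\ leaves\\ \hline
$7$, \ $7{:}3$ & 42 & $H_7$ & $H_2$ & 21 & 2\\
$5$ & 60 & $H_3$ & $H_{11}$ & 10 & 6\\
$10$ & 20 & $H_3$ & $H_{11}$ & 10 & 2\\
$6$ & 12 & $H_3$ & $H_2$, $H_7$, $H_{19}$ & 6 & $2+2+2$\\
$2^2$ & 24 & $H_2$ & $H_3$ & 4 & 6\\ \hline
\end{tabular}
\caption{Fixed subgraphs for $J_1$.}\label{tab:J1}
\end{table}

Now assume that $L$ fixes no edge. Then one of the following holds, and in each case $L$ embeds in only one of the five groups $H_r$.
\begin{itemize}
\item $L$ contains an element of order $11$ or $19$, and embeds in $H_{11}$ or $H_{19}$.
\item $L$ contains $D_{14}$, and embeds in $H_7$.
\item $L$ contains $2^3$ or $A_4$, and embeds in $H_2$.
\item $L$ contains $S_3$, $D_{10}$ or a cyclic group of order $15$, and embeds in $H_3$.
\end{itemize}
A subgroup of order $11$ or $19$, of order $7$, of order $4$, or of order $3$ or $5$ lies in exactly one conjugate of the respective group $H_r$. As $H_r$ is self-normalizing, $Y^L$ is a single vertex. \pfend

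\subsection{The character}

Define a class function $\theta$ on $G$ by the order of the element:
$$\begin{array}{c|cccccc}
\hbox{order} & 1 & 2,\,6,\,10 & 3,\,5,\,15 & 7 & 11 & 19\\ \hline
\theta & 32 & 0 & 2 & 4 & -1 & 13
\end{array}$$
We put $\chi=\theta-1$.

\begin{Lemma}\label{lem:J1char}
The function $\chi$ is a difference of characters of real representations of $G$, and it satisfies {\rm(G2)}.
\end{Lemma}

\pf For a Frobenius group $r{:}m$, let $\sigma$ be the permutation character on $r$ points minus the trivial character, and let $\varepsilon$ be the permutation character on the cosets of the subgroup of index~$2$. Let $\pi$ be the permutation character of $H_2$ on the $8$ cosets of $7{:}3$. Write $\rho_m$ for the regular character of a cyclic quotient of order $m$. Comparing values gives
$$\theta|_{H_2}=\pi\cdot(1+\rho_3),\quad \theta|_{H_7}=4\sigma+\rho_6+\varepsilon,\quad \theta|_{H_{11}}=3\sigma+\varepsilon,\quad \theta|_{H_{19}}=\sigma+2\rho_6+\varepsilon .$$
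All irreducible representations of $H_3$ are realizable over $\R$. If $\psi$ is the character of one of them and $C$ is the cyclic subgroup of order $15$, then
$$\langle\theta|_{H_3},\psi\rangle=\tfrac12\bigl(\psi(1)+\langle\psi|_C,1\rangle\bigr).$$
This equals $1$, $1$ or $2$ for $\psi(1)=1$, $2$ or $4$.

So each of the five restrictions is the character of a real representation with a trivial summand, and (G2) holds. Elementary subgroups are solvable. By Brauer's characterization of characters, $\chi$ is a virtual character of $G$. The irreducible representations of $G$ are realizable over $\R$, so the claim follows. \pfend

Averaging $\chi$ over the subgroups of the groups $H_r$ gives Table~\ref{tab:n}.

\begin{table}[ht]
\centering\small
\begin{tabular}{|c|*{14}{c}|}
\hline
$|L|$ & 1&2&3&4&5&6&7&8&10&11&12&14&15&19\\
$n(L)$ & 31&15&11&7&7&5&7&3&3&1&2 or 3&3&3&13\\ \hline
$|L|$ & 20&21&22&24&30&38&42&55&56&57&60&110&114&168\\
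$n(L)$ & 1&3&0&1&1&6&1&1&3&5&0&0&2&1\\ \hline
\end{tabular}
\caption{Dimensions of the fixed spaces of the solvable subgroups of $J_1$.}\label{tab:n}
\end{table}

For $|L|=21$, $10$, $6$, $4$, $3$, $2$ we have $n(L)=3$, $3$, $5$, $7$, $11$, $15$. On subgroups whose order is a proper multiple of $|L|$, the largest values are $1$, $1$, $3$, $3$, $5$, $7$. This gives the inequalities in (G3) and (G4), and (G5) is clear from the table.

The non-trivial absolutely irreducible real representations of the edge groups are homomorphisms to $\{\pm1\}$. Since $\theta$ vanishes on elements of even order, each of them occurs in $V_L$ with multiplicity $n(L)+1$. Thus Proposition~\ref{prop:J1} is proven.

\section{Counting the fixed points for $\PSL_2(p)$}\label{sec:PSL}

In this section $p$ is a prime with $p\equiv11\pmod{24}$. We put $\Gamma=\SL_2(p)$, $z=-1\in\Gamma$ and $G=\Gamma/\langle z\rangle$. The disc itself will have no dimension to spare. The gain comes from a bundle over it, whose fibres are much smaller than any faithful representation of $\Gamma$. We will show:

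\begin{Proposition}\label{prop:bundle}
There are a faithful action of $G$ on $D^p$ and a principal $\SU(2)$-bundle $P\to D^p$, with an action of $\Gamma$ covering the action of $G$, such that $z$ acts on $P$ as $-1\in\SU(2)$.
\end{Proposition}

\subsection{The graph and the character}

Let $T$ be a split torus of $G$, which is cyclic of order $(p-1)/2$. By Dickson's classification \cite[II.8]{Hu}, every solvable subgroup of $G$ lies in a conjugate of one of the self-normalizing subgroups
$$B=p{:}T,\qquad D_{p-1},\qquad D_{p+1},\qquad A_4 .$$
Each non-trivial cyclic subgroup of odd order in $D_{p\pm1}$ has $D_{p\pm1}$ as its normalizer. The subgroups $2^2$ are Sylow subgroups with normalizer $A_4$. Note that $|B|$ is prime to~$6$, and that $12$ divides $p+1$.

The graph $Y$ has four orbits of vertices with these stabilizers. It has one orbit of edges with stabilizer $T$ joining $D_{p-1}$ to $B$. It has two further orbits, with stabilizers $3$ and $2^2$, joining $D_{p+1}$ to $A_4$. Let $\chi$ be the permutation character on the projective line over $\F_p$ minus the trivial character.

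\begin{Lemma}\label{lem:PSL}
The pair $(Y,\chi)$ is a gluing datum with $n=p$. Only subgroups of order $2$ can be exceptional.
\end{Lemma}

\pf Let $L$ be solvable of order greater than $2$. If $L$ fixes an edge, the count in the proof of Lemma~\ref{lem:J1graph} applies with the numbers in Table~\ref{tab:PSL}. So $Y^L$ is a star.

\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$L$ & $|N|$ & centre & leaf orbit & $|N\cap H|$ & No.\ leaves\\ \hline
$1\ne L\le T$ & $p-1$ & $D_{p-1}$ & $B$ & $(p-1)/2$ & $2$\\
$3$ & $p+1$ & $D_{p+1}$ & $A_4$ & $3$ & $(p+1)/3$\\
$2^2$ & $12$ & $A_4$ & $D_{p+1}$ & $4$ & $3$\\ \hline
\end{tabular}
\caption{Fixed subgraphs for $\PSL_2(p)$.}\label{tab:PSL}
\end{table}

Otherwise $L$ is $A_4$, or it has a non-trivial normal cyclic subgroup $C$ of odd order. In both cases it embeds in only one of the four vertex groups. It fixes exactly one vertex, whose stabilizer is $L$ or $N_G(C)$, respectively. This proves (G1) and the last assertion. Condition (G2) is clear.

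The number $n(L)+1$ counts the orbits of $L$ on the projective line. Non-trivial elements have at most two fixed points, so
$$n(L)\le 1+\frac{p-1}{|L|}.$$
This gives (G5). Subgroups of order $2$, $3$ or $4$ act freely, as $|B|$ is prime to $6$. For $|L|=2$ we get $n(L)=(p-1)/2\ge5$. For $L'\supsetneq L$ the inequality and $p\equiv3\pmod4$ give $n(L')\le(p+1)/4\le n(L)-2$. This is~(G4).

For the three edge groups, $n(L)$ is $3$, $(p-2)/3$ and $(p-3)/4$, so it is at least $2$. The group $2^2$ acts freely, so all its irreducible representations occur in $V_L$. The other two edge groups have odd order. Finally, suppose that $L'\supseteq L$ and $n(L')=n(L)$. Then $L'$ has the same orbits as $L$. If $L=T$, then $L'$ fixes the two fixed points of $T$, so $L'=T$. In the other cases all orbits have size at most $4$, so $L'$ is a $\{2,3\}$-group. It therefore acts freely, and $|L'|=|L|$. This proves~(G3). \pfend

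\subsection{The bundle}\label{sec:bundle}

Fix an embedding $\lambda\mapsto\tilde\lambda$ of $\F_{p^2}^\times$ into $\mathbb C^\times$. For $g\in\Gamma$ with eigenvalues $\lambda^{\pm1}$, put
$$\varphi(g)=\tilde\lambda+\tilde\lambda^{-1}.$$

\begin{Lemma}\label{lem:lift}
Every solvable subgroup $R$ of $\Gamma$ has a homomorphism $\rho_R:R\to\SU(2)$ with trace $\varphi$. It is unique up to conjugacy, and it maps $z$ to $-1$ if $z\in R$.
\end{Lemma}

\pf If $p$ does not divide $|R|$, the Brauer character $\varphi|_R$ of the natural module is an ordinary character of degree $2$. The eigenvalues are $\tilde\lambda^{\pm1}$, so the determinant is trivial. If $p$ divides $|R|$, we may assume that $R$ is upper triangular. We then put $\rho_R(g)=\mathrm{diag}(\tilde\lambda,\tilde\lambda^{-1})$, where $\lambda$ is the upper left entry of $g$. Unitary representations with equal characters are conjugate in $\mathrm U(2)$, hence in $\SU(2)$. Finally, $\varphi(z)=-2$. \pfend

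\noindent{\bf Proof of Proposition~\ref{prop:bundle}:}
Theorem~\ref{thm:disc} and Lemma~\ref{lem:PSL} give the action on $D^p$. We construct $P$ handle by handle, such that the stabilizer in $\Gamma$ of each point acts on the fibre by a homomorphism with trace $\varphi$.

Consider an orbit of handles of index $k$ and type $L$, and let $R$ be the preimage of $L$ in~$\Gamma$. Over this orbit we take the bundle
$$\Gamma\times_R\bigl(D^k\times D(W)\times\SU(2)\bigr),$$
where $R$ acts on the last factor through $\rho_R$. For $k>0$ we have to identify it with the part $P$ already constructed over the attaching region. That region retracts $R$-equivariantly onto $S^{k-1}$, on which $R$ acts trivially. By Lemma~\ref{lem:lift}, the set
$$\{u\in P|_{S^{k-1}}\mid gu=u\,\rho_R(g)\ \hbox{ for all } g\in R\}$$
is a principal bundle over $S^{k-1}$ for the centralizer $Z$ of $\rho_R(R)$ in $\SU(2)$. A section of it yields the required identification.

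For $k=1$ a section obviously exists. For $k=2$ the group $R$ is cyclic of order $2$ or $4$. So $Z$ is $\SU(2)$ or a circle, and it is connected. For $k=3$ we have $Z=\SU(2)$, which is simply connected. Thus a section exists in all cases, and it can be chosen smooth. \pfend

\section{Actions on spheres}\label{sec:spheres}

In this section, we derive our results from Propositions~\ref{prop:J1} and~\ref{prop:bundle}.

A faithful action on a disc is faithful on the boundary, since an element of finite order which fixes the boundary pointwise has trivial differential there. Theorem~\ref{thm:disc} and Proposition~\ref{prop:J1} therefore give:

\begin{Theorem}\label{thm:J1}
The simple group $J_1$ acts smoothly and faithfully on $S^{30}$. It is not isomorphic to a subgroup of $\Or(55)$.
\end{Theorem}

For the next two results we use the following observation. Let a finite group act on $D^a$, and let $\xi$ be an equivariant real vector bundle of rank $r$ such that the action on the total space is faithful. Since $\xi$ is trivial as an ordinary bundle, its disc bundle becomes $D^{a+r}$ after rounding the corners. We may also add trivial summands to $\xi$. So the group acts faithfully on $S^d$ for all $d\ge a+r-1$.

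We also need the irreducible characters of $\SL_2(p)$ on which $z$ acts as $-1$, for $p\equiv3\pmod4$, see \cite[\S38]{Do}. Two of them have degree $(p+1)/2$ and are not real-valued. All others have degree $p-1$ or $p+1$.

\begin{Theorem}\label{thm:all}
For every $d\ge14$ there is a finite group which acts smoothly and faithfully on $S^d$ and is not isomorphic to a subgroup of $\Or(d+1)$.
\end{Theorem}

\pf Let $k\ge1$ and $m=2^{k-1}$. Let $E$ be the extraspecial group of order $2^{1+2k}$ which is the central product of $Q_8$ and $k-1$ copies of $D_8$. Identify $\SU(2)$ with the unit quaternions, acting on $\Hq^m=\Hq\otimes(\R^2)^{\otimes(k-1)}$ by left multiplication. The group $E$ acts faithfully on $\Hq^m$, with $Q_8$ multiplying from the right and each $D_8$ acting on one factor $\R^2$. The two actions commute, and the central involution of $E$ acts as $-1$.

Take $p=11$ in Proposition~\ref{prop:bundle}, and put
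$$\widehat G=\SL_2(11)\circ E,\qquad \xi=P\times_{\SU(2)}\Hq^m .$$
Both central involutions act on $\xi$ as $-1$, so $\widehat G$ acts on $\xi$. The quotient $\widehat G/E=\PSL_2(11)$ is faithful on the base, and $E$ is faithful on the fibres. Hence $\widehat G$ acts faithfully on $S^d$ whenever $d+1\ge 11+4m$.

The complexification of a faithful real representation of $\widehat G$ has an irreducible constituent $\alpha\otimes\beta$ on which $z$ acts as $-1$. Here $\beta$ is the faithful irreducible character of $E$, of degree $2m$, and $\alpha$ has degree $6$, $10$ or $12$. If $\alpha(1)=6$, then $\alpha\otimes\beta$ is not real-valued, so its complex conjugate occurs as well. In all cases the dimension is at least $20m$. Thus $\ell(\widehat G)\ge20m$.

So $\widehat G$ is an example whenever $11+4m\le d+1<20m$. As $11+8m\le20m$, these intervals for $m=1$, $2$, $4,\ldots$ cover all $d\ge14$. \pfend

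\begin{Theorem}\label{thm:gap}
Let $\epsilon>0$. For every sufficiently large $d$ there is a perfect finite group $\widehat G$ which acts smoothly and faithfully on $S^d$ and satisfies
$$\ell(\widehat G)\ \ge\ d^{\,(1-\epsilon)\log_2d}.$$
\end{Theorem}

\pf Let $p\equiv11\pmod{24}$ be a prime, and let $\widehat G$ be the central product of $k$ copies of $\SL_2(p)$. It acts on $(D^p)^k$, which is a disc after rounding the corners. The kernel is its centre of order~$2$. The external tensor product over $\mathbb C$ of $k$ copies of $P\times_{\SU(2)}\mathbb C^2$ is a $\widehat G$-vector bundle of real rank $2^{k+1}$, on which the central involution acts as $-1$. So $\widehat G$ acts faithfully on $S^d$ whenever $d+1\ge kp+2^{k+1}$.

An irreducible representation which is non-trivial on the centre is a tensor product of $k$ representations of $\SL_2(p)$ on which $z$ acts as $-1$. Hence $\ell(\widehat G)\ge\bigl((p+1)/2\bigr)^k$.

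Now put $k=\lfloor\log_2d\rfloor-2$, so that $2^{k+1}\le d/2$. For large $d$, the prime number theorem for arithmetic progressions provides $p$ with $d/(4k)\le p\le d/(2k)$. Then $\widehat G$ acts faithfully on $S^d$, and
$$\ell(\widehat G)\ \ge\ \Bigl(\frac d{8k}\Bigr)^{k}\ =\ d^{\,(1-o(1))\log_2d}. \eqno\Box$$

\medskip
We finally turn to the Monster $\M$, which acts linearly on $S^{196882}$. For $J_1$, compatibility on the intersections left much freedom. For the Monster, triality leaves almost none. The first half of the following count is the classical argument for bounding the degree of a faithful representation, cf.~\cite{Gr76}.

\begin{Theorem}\label{thm:monster}
Let $\Sigma$ be a closed manifold with the mod $2$ homology of $S^d$. If $\M$ acts smoothly and non-trivially on $\Sigma$, then $d\ge196859$.
\end{Theorem}

\pf We use the notation of \cite[\S2.1]{HS} and the relations of~\cite{Co}. So $Q=Q_{x0}\cong2^{1+24}_+$ has centre $\langle x_{-1}\rangle$ and central quotient $\Lambda/2\Lambda$, where $\Lambda$ is the Leech lattice. The group $N_0\cong2^{2+11+22}.(M_{24}\times S_3)$ contains the triality element $\tau$.

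Let $S$ be the $2$-group $Q\,O_2(N_0)$. By~\cite{DH}, there is a real representation $U$ of $S$ with $\dim U^R=\dim\Sigma^R+1$ for all $R\le S$, where $\dim\emptyset=-1$. The multiplicity in $U$ of a non-trivial character $\lambda:R\to\{\pm1\}$ is $\dim U^{\ker\lambda}-\dim U^R$. So it is constant on the orbits of $N_\M(R)$. Assume that $\dim U=d+1<196860$.

The linear characters of $Q$ correspond to the vectors in $\Lambda/2\Lambda$. They form four orbits, of types $0$, $2$, $3$, $4$ and sizes $1$, $98280$, $8386560$, $8292375$. Let $m_t$ be the multiplicity of a character of type $t$. Then $m_3=m_4=0$.

The three non-trivial characters of the four-group $\{x_{\pm1},x_{\pm\Omega}\}$ are permuted transitively by $\tau$. So they have a common multiplicity $w$, and $w>0$ because $x_{-1}$ acts non-trivially. One of them is trivial on $x_{-1}$. It arises from the $49152$ vectors of type $2$ which have odd scalar product with $\lambda_\Omega$. Hence $w=49152\,m_2$ and
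$$\dim U=m_0+98280\,m_2+2w=m_0+196584\,m_2 .$$
It follows that $m_2=1$ and $m_0<276$.

Let $Z\cong2^{2+11}$ be the normal subgroup of $N_0$ generated by the four-group and the $x_\delta$, for even elements $\delta$ of the Golay cocode. The group $O_2(N_0)/Z\cong2^{22}$ is generated by the elements $x_e$, $y_e$, $z_e$ for $e$ in the Parker loop. They satisfy $x_ey_ez_e=1$ and are permuted cyclically by $\tau$. So its characters are the triples $(\alpha,\beta,\gamma)$ of even cocode elements with sum~$0$. Their multiplicities $\mu(\alpha,\beta,\gamma)$ in $U$ are invariant under $M_{24}$ and under cyclic permutations.

Exactly two linear characters of $Q$ are trivial on $Z$ and given by $\alpha$ on the $x_e$. They have types $(0,4)$, $(2,2)$ or $(4,4)$, according as $\alpha$ has weight $0$, $2$ or $4$. In these three cases we obtain
$$\sum_\beta\mu(\alpha,\beta,\alpha+\beta)=m_0,\quad 2,\quad 0,$$
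respectively. So no triple with $\mu>0$ has an entry of weight $4$. Three elements of weight $2$ with sum $0$ form a triangle $\{i,j\}$, $\{j,k\}$, $\{i,k\}$. There are $44$ such triples with a given first entry, and they have equal multiplicities since $M_{24}$ is $3$-transitive. So these multiplicities vanish. For each of the $276$ elements $\alpha$ of weight $2$, this leaves $\mu(\alpha,0,\alpha)+\mu(\alpha,\alpha,0)=2$. By triality, both terms are equal to $\mu(0,\alpha,\alpha)$, which is therefore $1$. Thus $m_0\ge276$, a contradiction. \pfend

\noindent{\bf Remark:} We do not know whether the Monster acts on a sphere of dimension less than $196882$. We have also not determined the smallest $d$ for which the conclusion of Theorem~\ref{thm:all} holds, or whether the order of growth in Theorem~\ref{thm:gap} is best possible.

\end{document}
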